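\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fac}[thm]{Fact}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}
\def\bbE{\mathbb{E}}
\def\bbR{\mathbb{R}}
\def\bbZ{\mathbb{Z}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\bA{\boldsymbol{A}}
\def\bC{\boldsymbol{C}}
\def\bF{\boldsymbol{F}}
\def\bI{\boldsymbol{I}}
\def\bP{\boldsymbol{P}}
\def\bmm{\boldsymbol{m}}
\def\de{\mathsf{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

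\title{Correlations of long-range Ising spin glasses at critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Ising spin glass on $\bbZ^d$ with independent centered Gaussian couplings whose variances are summable and at least of order $|x-y|^{-d-\alpha}$, where $0<\alpha<d$. We prove an infrared bound that holds at every temperature. It implies that the spin glass order parameter is continuous in the temperature, that it vanishes at the critical point $\beta_c\in(0,\infty)$, and that in infinite volume
\[
  \sum_{|x|\le \ell}\bbE\la\sigma_0\sigma_x\ra_{\beta_c}^2=O(\ell^\alpha\log\ell)\,.
\]
Up to the logarithm, this is the upper bound in the prediction $\eta=2-\alpha$ of Kotliar, Anderson and Stein. The matching lower bound remains open. The main step shows that long bonds can be traded for slightly weaker bonds of range $\ell$ at a cost of $O(\log\ell)$ in free energy per block of side $\ell$, whatever the other couplings are.
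\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}
\label{s:intro}

The critical point of the Sherrington--Kirkpatrick (SK) model is now well understood. Du and Huang \cite{DH26a} proved that the mean square overlap of $N$ spins at criticality is of order $N^{-2/3}$, and later found its limiting law \cite{DH26b}. The SK model was meant as an approximation to spin glasses in space, and about their critical points much less is known. This paper studies the critical point of a spin glass on $\bbZ^d$ with power-law interactions.

Fix $d\ge1$, $0<\alpha<d$ and $A<\infty$, and write $|x|$ for the sup norm on $\bbZ^d$. Let $D$ be an even function on $\bbZ^d\setminus\{0\}$ with
\begin{equation}\label{e:D}
  \sum_{x\ne0}D(x)=1\,,\qquad D(x)\ge A^{-1}|x|^{-d-\alpha}\,.
\end{equation}
On the torus $\Lambda_n=(\bbZ/n\bbZ)^d$, which has $N=n^d$ sites, let $D_n(x)$ be the sum of $D(z)$ over $z\equiv x \pmod n$. The Hamiltonian is
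\[
  H_n(\sigma)=\sum_{\{x,y\}\subset\Lambda_n,\,x\neq y}J_{xy}\sigma_x\sigma_y\,,\qquad \sigma\in\{\pm1\}^{\Lambda_n}\,,
\]
where the $J_{xy}$ are independent centered Gaussians of variance $D_n(x-y)$. Let $\la\cdot\ra$ denote the average over independent samples $\sigma^1,\sigma^2,\ldots$ from the Gibbs measure proportional to $e^{\beta H_n}$. The overlap in a window $B\subset\Lambda_n$ is
\[
  R_B=\frac1{|B|}\sum_{x\in B}\sigma^1_x\sigma^2_x\,,
\]
and we write $R=R_{\Lambda_n}$. The two-point function and the order parameter are
\[
  G_{n,\beta}(x)=\bbE\la\sigma_0\sigma_x\ra^2\,,\qquad
  M_n(\beta)=\bbE\la R^2\ra=\frac1N\sum_{x\in\Lambda_n}G_{n,\beta}(x)\,.
\]

The case $d=1$, $D(x)\propto|x|^{-1-\alpha}$ is the model of Kotliar, Anderson and Stein \cite{KAS83}. It is widely used in place of short-range models, since varying $\alpha$ imitates varying the dimension. The critical exponents are expected to be those of the SK model for $\alpha<d/3$, and to be non-classical for $\alpha>d/3$. One exponent is predicted exactly in both regimes.

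\begin{conj}[\cite{KAS83} for $d=1$; see also \cite{Sak73,BMY86}]\label{c:KAS}
Let $D(x)\propto|x|^{-d-\alpha}$ with $\alpha<\min(d,2)$. The order parameter rises continuously from zero at some $\beta_c\in(0,\infty)$. At $\beta_c$ the infinite-volume two-point function is of order $|x|^{\alpha-d}$. In other words, $\eta=2-\alpha$.
\end{conj}

We prove the continuity in this conjecture. We also prove its upper bound, averaged over boxes and up to a logarithm. Both hold for every kernel satisfying \eqref{e:D}. Set
\[
  \kappa=\frac{d-\alpha}{2d-\alpha}\,,\qquad
  \eps_n=\sum_{z\ne0}D(z)\min\Big(1,\frac{|z|}n\Big)\,.
\]
Note that $1/n\le\eps_n\le1$ and $\eps_n\to0$.

\begin{thm}\label{t:main}
Assume \eqref{e:D}. The following holds with $C=C(d,\alpha,A)$.
\begin{enumerate}[label=(\alph*)]
\item\label{i:limit} For every $\beta>0$ the limits $G_\beta(x)=\lim_nG_{n,\beta}(x)$ and $M(\beta)=\lim_nM_n(\beta)$ exist, and
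\[
  \lim_{\ell\to\infty}\ell^{-d}\sum_{|x|\le\ell}|G_\beta(x)-M(\beta)|=0\,.
\]
\item\label{i:cont} The function $M$ is H\"older continuous. The critical point $\beta_c=\inf\{\beta:M(\beta)>0\}$ lies in $[\frac14,C]$, and $M(\beta_c)=0$.
\item\label{i:eta} If $M(\beta)=0$, and in particular if $\beta\le\beta_c$, then for all $\ell\ge2$,
\[
  \sum_{|x|\le\ell}G_\beta(x)\le C\ell^\alpha\log\ell\,.
\]
\item\label{i:near} For all $0<\tau\le\frac12$ and all $n$,
\[
  M(\beta_c+\tau)\le C\tau^{2\kappa}\log(1/\tau)\,,\qquad
  M_n(\beta_c)\le C\eps_n^{\kappa}\log(e/\eps_n)\,.
\]
\end{enumerate}
\end{thm}

Thus no temperature shows intermediate decay. On average over boxes, correlations either do not decay at all or decay at least as fast as $|x|^{\alpha-d}\log|x|$. Theorem~\ref{t:main} is deduced from the following finite-volume inequality, which takes the place of the infrared bound for ferromagnets.

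\begin{thm}[Infrared bound]\label{t:ir}
Assume \eqref{e:D}. Let $\beta>0$ and $1\le\ell\le n$, and put $b=\beta^2\ell^{d-\alpha}$. Let $B$ be a subset of a cube of side $\ell$ in $\Lambda_n$, with $|B|\ge\ell^d/2$. Then for all $\delta\in(0,1)$,
\[
  \bbE\la R^2\ra\le\bbE\la R_B^2\ra\le(1+\delta)\,\bbE\la R^2\ra+C\delta^{-5}\,\frac{\log(e+b)}{b}\,,
\]
where $C=C(d,\alpha,A)$.
\end{thm}

\begin{rmk}
There is no small parameter and no spread-out assumption, and the non-classical range $\alpha>d/3$ is included. Condition \eqref{e:D} allows a nearest-neighbor Edwards--Anderson model with an arbitrarily weak tail added. When $d\ge3$ and $\alpha$ is close to $d$, Sak's criterion \cite{Sak73} predicts that this tail is irrelevant at $\beta_c$. So Theorem~\ref{t:main} covers models that are believed to share the critical behavior of the nearest-neighbor model. For those models we do not expect part~\ref{i:eta} to be sharp.
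\end{rmk}

\begin{rmk}[What is not proved]
We do not prove the lower bound in Conjecture~\ref{c:KAS}, and we say nothing about the purely nearest-neighbor model. We do not know that $M>0$ on all of $(\beta_c,\infty)$. Since $M$ is a second moment, its continuity does not exclude a jump in the top of the support of the overlap. The exponents in part~\ref{i:near} should not be sharp: for $\alpha<d/3$ one expects the SK orders $\tau^2$ and $N^{-2/3}$.
\end{rmk}

\subsection{Related work}

Khanin and Sinai \cite{KS79} proved that the free energy of long-range spin glasses exists. Fr\"ohlich and Zegarli\'nski \cite{FZ87} analyzed the high-temperature phase. For $d=1$ and $\alpha>1$ there is no transition \cite{COvE87}. Franz and Toninelli \cite{FT04} showed that the free energy converges to that of the SK model in the Kac limit, where the range of interaction tends to infinity. Pei \cite{Pei26} recently proved spin glass order on the three-dimensional Migdal--Kadanoff lattice. The locking of the overlaps of weakly coupled blocks, which Theorem~\ref{t:ir} quantifies, is studied by physics methods in \cite{FPR26}. We know of no earlier bound on critical correlations, and no earlier continuity theorem, for a spin glass on $\bbZ^d$ with symmetric couplings. That $\beta_c$ is finite comes out here as a by-product.

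For long-range ferromagnets, Dyson \cite{Dys69} proved the existence of order by comparing magnetizations at successive scales, and our argument in \S\ref{s:ir} follows his outline. Infrared bounds \cite{FSS76,FILS78} and continuity of the magnetization \cite{ADS15} rest on reflection positivity and correlation inequalities, which are not available here. For long-range percolation with $\alpha<d$, the analogues of parts~\ref{i:cont} and~\ref{i:eta} are due to Berger \cite{Ber02} and Hutchcroft \cite{Hut22}.

In mean field, Talagrand \cite{Tal11} bounded the critical mean square overlap by $O(N^{-1/2})$, Du and Huang \cite{DH26a,DH26b} found its exact behavior, and the free energy was followed across the critical window in \cite{CLSX26}. Our main technical debt is to the quantitative Parisi formula of Aronow and Lopatto \cite{AL26}, as we explain next.

\subsection{Main idea: shortening bonds at almost no cost}

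Du and Huang control the critical overlap by comparison with a better understood model, together with log-concavity in the disorder. We use the same two ingredients in a different form. No solvable model has the same critical point as ours, so we compare the model with itself after a change in the range of some of its bonds.

Move a little coupling variance from range $2\ell$ to range $\ell$. To first order, the free energy falls in proportion to the difference of the mean square overlaps at the two scales. We show that it can fall by only $O(\log\ell)$ per block of side $\ell$, provided that the new bonds are slightly weaker than the old ones. The bonds of range $\ell$ in one block have total variance of order $b=\beta^2\ell^{d-\alpha}$. So the overlaps at the two scales agree up to a factor close to $1$ and an additive error of order $(\log b)/b$.

To compare the two ranges we pass through an auxiliary Parisi field, as in Guerra's interpolation \cite{Gue03}. From \cite{AL26} we take the following method. One minimizes the finite-volume Parisi functional along the interpolation, bounds a susceptibility by the second-order condition at the minimizer, and applies the Brascamp--Lieb inequality conditionally on a Gibbs sample. Second-order conditions at contact points were used earlier by Mourrat \cite{Mou21}. Lemmas~\ref{l:contact} and~\ref{l:BL} are the versions of the corresponding steps of \cite{AL26} for a spatial window and an arbitrary background.

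The errors in \cite{AL26} are additive. They are too large to detect the exponent in Conjecture~\ref{c:KAS}, because the critical overlap is itself small. The new steps are a concentration estimate whose error is relative to the size of the overlap (Lemma~\ref{l:relative}), an interpolation run at unequal speeds that absorbs this error (Proposition~\ref{p:range}), and the induction over scales.

\subsection*{Notation}

In \S\ref{s:concave}--\ref{s:range}, $C$ denotes a universal constant. In \S\ref{s:ir}--\ref{s:critical}, the constants $c,C>0$ may depend on $d,\alpha,A$. They may change from line to line. We write $\|\cdot\|$ for the Euclidean norm and $\preceq$ for the positive semidefinite order.

\section{Proof overview}
\label{s:overview}

Fix $\Lambda=\Lambda_n$ and let $\Sigma=\{\pm1\}^\Lambda$. A \emph{profile} is an even function $v:\Lambda\to[0,\infty)$. With independent standard Gaussians $g=(g_{xy})_{x,y\in\Lambda}$, set
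\[
  H_v(\sigma)=\sum_{x,y\in\Lambda}\sqrt{\frac{v(x-y)}2}\,g_{xy}\sigma_x\sigma_y\,,\qquad
  \varphi(v)=\frac1N\bbE\log\Big(2^{-N}\sum_{\sigma\in\Sigma}e^{H_v(\sigma)}\Big)-\frac14\sum_{x\in\Lambda}v(x)\,.
\]
Thus $\varphi$ is the quenched minus the annealed free energy per site. Let $G_v(x)=\bbE\la\sigma_0\sigma_x\ra^2$ for the Gibbs measure of $H_v$. The value $v(0)$ does not affect this measure. The model of \S\ref{s:intro} corresponds to $v=\beta^2D_n$ away from $0$.

For a probability vector $f$ on $\Lambda$, define
\[
  R_f=\sum_xf(x)\sigma^1_x\sigma^2_x\,,\qquad w_f(z)=\sum_xf(x)f(x+z)\,.
\]
Then $w_f$ is a profile of total mass $1$, and by translation invariance
\begin{equation}\label{e:wG}
  \bbE\la R_f^2\ra=\sum_zw_f(z)G_v(z)\,.
\end{equation}

The proof rests on two inequalities for $\varphi$. The first is the tangent inequality for a concave function of $\sqrt v$.

\begin{ppn}[Proved in \S\ref{s:concave}]\label{p:concave}
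For all profiles $v,v'$,
\[
  \varphi(v')\le\varphi(v)-\frac12\sum_xG_v(x)\sqrt{v(x)}\Big(\sqrt{v'(x)}-\sqrt{v(x)}\Big)\,.
\]
\end{ppn}

The second compares interactions of different ranges on top of a common background.

\begin{ppn}[Proved in \S\ref{s:range}]\label{p:range}
There is a universal constant $C$ such that for every profile $v$, all probability vectors $f,f'$, all $t>0$ and all $\delta\in(0,\frac12]$,
\[
  \varphi\big(v+(1-\delta)t\,w_f\big)\ge\varphi(v+t\,w_{f'})-C\delta^{-4}\|f\|^2\log\big(e+t\|f\|^{-2}\big)\,.
\]
\end{ppn}

Two features of this bound matter. It is uniform in the background $v$, so no information about the short-range couplings is needed. Also, the error grows only logarithmically in $t$.

Take $f,f'$ uniform on cubes of sides $\ell,2\ell$, and $t\asymp\delta\beta^2\ell^{-\alpha}$. In the profile of our model, replace $tw_{f'}$ by $(1-\delta)tw_f$. Proposition~\ref{p:concave} says that $\varphi$ falls by at least about $\frac t4(\bbE\la R_f^2\ra-\bbE\la R_{f'}^2\ra)$. Proposition~\ref{p:range} says that it falls by at most about $\delta^{-4}\ell^{-d}\log b$. Dividing by $t$ gives an error of order $\delta^{-5}(\log b)/b$. These errors are summable over dyadic scales because $\alpha<d$.

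\subsection*{Organization of the proof}
\begin{itemize}
\item In \S\ref{s:concave} we prove Proposition~\ref{p:concave}, along with a Lipschitz bound for the two-point function.
\item In \S\ref{s:range} we introduce the Parisi field and prove Proposition~\ref{p:range}.
\item In \S\ref{s:ir} we prove Theorem~\ref{t:ir}.
\item In \S\ref{s:critical} we pass to infinite volume and prove Theorem~\ref{t:main}.
\end{itemize}

\section{Concavity in the coupling strengths}
\label{s:concave}

\begin{fac}[{\cite[Theorem 4.1]{BL76}}]\label{f:BL}
Let $e^{-\mathcal V}$ be a probability density on $\bbR^k$ with $\mathcal V\in C^2$ and $\nabla^2\mathcal V$ positive definite. For every square-integrable $\Phi\in C^1$,
\[
  \Var(\Phi)\le\bbE\big[\nabla\Phi^\top(\nabla^2\mathcal V)^{-1}\nabla\Phi\big]\,.
\]
\end{fac}

The next lemma does not need translation invariance. It uses the log-concavity of the disorder given a Gibbs sample, as in \cite{AL26}, and we claim no priority for it. Let $\Lambda$ be any finite set. For $u\in\bbR^{\Lambda\times\Lambda}$, define
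\[
  H^u(\sigma)=\sum_{x,y}u_{xy}g_{xy}\sigma_x\sigma_y\,,\qquad
  Z=2^{-|\Lambda|}\sum_\sigma e^{H^u(\sigma)}\,,\qquad
  \psi(u)=\bbE\log Z-\frac12\|u\|^2\,,
\]
and let $G^u_{xy}=\bbE\la\sigma_x\sigma_y\ra^2$ for the Gibbs measure of $H^u$.

\begin{lem}\label{l:hessian}
We have $\partial\psi/\partial u_{xy}=-u_{xy}G^u_{xy}$ and $-\bI\preceq\nabla^2\psi\preceq0$.
\end{lem}

\begin{proof}
The first claim is Gaussian integration by parts. Fix a direction $z\in\bbR^{\Lambda\times\Lambda}$ and let $\Phi=\sum z_{xy}g_{xy}\sigma_x\sigma_y$, where $\sigma$ is a Gibbs sample given $g$. The second derivative of $\bbE\log Z$ along $z$ is $\bbE\Var(\Phi\,|\,g)$, which lies between $0$ and $\Var(\Phi)$. So it suffices to show $\Var(\Phi)\le\|z\|^2$.

Given $\sigma$, the density of $g$ is proportional to $\exp(-\frac12\|g\|^2+H^u(\sigma)-\log Z)$. Here $H^u(\sigma)$ is linear in $g$ and $\log Z$ is convex in $g$. Fact~\ref{f:BL} therefore gives $\Var(\Phi\,|\,\sigma)\le\|z\|^2$. For $\chi\in\{\pm1\}^\Lambda$, the gauge transformation
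\begin{equation}\label{e:gauge}
  g_{xy}\mapsto\chi_x\chi_yg_{xy}\,,\qquad\sigma_x\mapsto\chi_x\sigma_x
\end{equation}
preserves $\Phi$ and the joint law of $(g,\sigma)$. Hence $\bbE[\Phi\,|\,\sigma]$ is constant, and $\Var(\Phi)=\bbE\Var(\Phi\,|\,\sigma)\le\|z\|^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:concave}]
For $u_{xy}=\sqrt{v(x-y)/2}$ we have $\psi(u)=N\varphi(v)$. Define $u'$ from $v'$ in the same way. The claim is the inequality $\psi(u')\le\psi(u)+\nabla\psi(u)\cdot(u'-u)$, divided by $N$.
\end{proof}

\begin{cor}\label{c:lip}
For all $u,u'$, we have $\sum_{x,y}u_{xy}^2(G^u_{xy}-G^{u'}_{xy})^2\le4\|u-u'\|^2$.
\end{cor}

\begin{proof}
Entrywise, $|u(G^u-G^{u'})|\le|uG^u-u'G^{u'}|+|u-u'|$, since $0\le G^{u'}\le1$. By Lemma~\ref{l:hessian}, $\nabla\psi$ is $1$-Lipschitz, so the first term has norm at most $\|u-u'\|$.
\end{proof}

\section{The Parisi field and the comparison of ranges}
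\label{s:range}

This section proves Proposition~\ref{p:range}. Throughout, $\Lambda=\Lambda_n$ is fixed.

\subsection{The finite-volume Parisi recursion}

Fix $T>0$. For a probability measure $\rho$ on $[0,T]$, write $a(r)=\rho([0,r])$. We regard a Hamiltonian as a vector $h\in\bbR^\Sigma$. For $O\in\bbR^\Sigma$, let $\partial_O$ be the derivative in $h$ along $O$. We write $\partial_x$ when $O(\sigma)=\sigma_x$, and $\nabla=(\partial_x)_{x\in\Lambda}$. For $X\in\bbR^\Lambda$, let $(X,\cdot)\in\bbR^\Sigma$ be the function $\sigma\mapsto\sum_xX_x\sigma_x$.

Suppose first that $\rho$ has finite support. Let $U(r,h)$ solve
\begin{equation}\label{e:pde}
  \partial_rU+\frac12\sum_x\Big(\partial_x^2U+a(r)(\partial_xU)^2\Big)=0\,,\qquad
  U(T,h)=\log\Big(2^{-N}\sum_\sigma e^{h(\sigma)}\Big)-\frac{NT}2\,.
\end{equation}
On an interval $[r,r')$ where $a$ is constant, the solution is given by
\begin{equation}\label{e:CH}
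  U(r,h)=a^{-1}\log\bbE\exp\big(aU(r',h+(W_{r'}-W_r,\cdot))\big)\,,
\end{equation}
which is read as a plain expectation if $a=0$. Here $W$ is a standard Brownian motion in $\bbR^\Lambda$, independent of $g$. By H\"older's inequality, $U$ is convex in $h$.

Given a profile $v$, let $X_0=0$ and
\[
  \de X_r=a(r)\nabla U(r,h_r)\,\de r+\de W_r\,,\qquad h_r=H_v+(X_r,\cdot)\,.
\]
Given $g$ and $W$, sample $\sigma$ with probability proportional to $e^{h_T(\sigma)}$. Let $\cF_r$ be generated by $g$ and $(W_s)_{s\le r}$. Define
\[
  \bmm_r=\bbE[\sigma\,|\,\cF_r]\,,\qquad\bC_r=\Cov(\sigma\,|\,\cF_r)\,,\qquad\bA_r=\big(\partial_x\partial_yU(r,h_r)\big)_{x,y}\,,
\]
and, for a probability vector $f$,
\begin{gather*}
  S(r)=\frac1N\bbE\|\bmm_r\|^2\,,\qquad
  Q_f(r)=\sum_{x,y}f(x)f(y)\,\bbE\Big[\bbE[\sigma_x\sigma_y\,|\,\cF_r]^2\Big]\,,\\
  \varphi(v,\rho)=\frac1N\bbE U(0,H_v)-\frac14\sum_xv(x)\,.
\end{gather*}
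Draw two spins independently from the conditional law of $\sigma$ given $\cF_r$. By translation invariance their overlap $R_f$ has mean $S(r)$, and its second moment is $Q_f(r)$. In particular $Q_f\ge S^2$. Also $Q_f$ is nondecreasing, by Jensen's inequality. If $\rho=\delta_0$ then $U(r,h)=U(T,h)+N(T-r)/2$, so $\varphi(v,\delta_0)=\varphi(v)$.

The following facts are standard. We include the proof to fix the normalizations.

\begin{lem}\label{l:standard}
These objects extend to all probability measures $\rho$ on $[0,T]$, so that $\varphi(v,\rho)$, $S(r)$, $S'(r)$ and $Q_f(r)$ are jointly continuous in $(v,r,\rho)$ for the weak topology on $\rho$. Moreover:
\begin{enumerate}[label=(\alph*)]
\item\label{i:AC} $a(r)\bC_r\preceq\bA_r$ and $S'(r)=N^{-1}\bbE\Tr\bA_r^2$.
\item\label{i:dv} For $\tau\ge0$, $\frac{\de}{\de\tau}\varphi(v+\tau w_f,\rho)=-\frac14\int Q_f\,\de\rho$, where $Q_f$ is computed for the profile $v+\tau w_f$.
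\item\label{i:drho} If $\tilde\rho$ has distribution function $\tilde a$, then
\[
  \frac{\de}{\de\lambda}\varphi\big(v,(1-\lambda)\rho+\lambda\tilde\rho\big)\Big|_{\lambda=0+}=\frac12\int_0^T(\tilde a-a)S\,\de r\,,\qquad
  |\varphi(v,\tilde\rho)-\varphi(v,\rho)|\le\frac12\int_0^T|\tilde a-a|\,\de r\,.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho$ have finite support. Differentiate \eqref{e:pde} along $O$ and apply It\^o's formula. This shows that $\mathcal M_r=\partial_OU(r,h_r)$ is a martingale with $\de\mathcal M_r=\nabla\partial_OU\cdot\de W_r$. Its terminal value is $\bbE[O(\sigma)\,|\,\cF_T]$, so $\mathcal M_r=\bbE[O(\sigma)\,|\,\cF_r]$. In particular $\bmm_r=\nabla U(r,h_r)$ and $\de\bmm_r=\bA_r\,\de W_r$, which gives the formula for $S'$.

Differentiating twice shows that $\partial_O^2U(r,h_r)+\int_0^ra\,\de[\mathcal M]$ is a martingale, where $[\mathcal M]$ is the quadratic variation. Also $\partial_O^2U(T,h_T)=\Var(O(\sigma)\,|\,\cF_T)$. By Fubini's theorem,
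\begin{equation}\label{e:second}
  \partial_O^2U(r,h_r)=\int\bbE\big[\Var(O(\sigma)\,|\,\cF_{\max(r,s)})\,\big|\,\cF_r\big]\,\rho(\de s)\,.
\end{equation}
Keeping only $s\le r$ and taking $O$ linear gives $a(r)\bC_r\preceq\bA_r$. Gaussian integration by parts gives
\[
  \frac{\de}{\de\tau}\bbE U(0,H_{v+\tau w_f})=\frac14\sum_{x,y}w_f(x-y)\,\bbE\,\partial^2_{\sigma_x\sigma_y}U(0,H_{v+\tau w_f})\,.
\]
Now \eqref{e:second} at $r=0$ and translation invariance give \ref{i:dv}.

For finitely supported $\tilde\rho$, the derivative $\dot U$ of $U$ in $\lambda$ vanishes at $r=T$ and solves
\[
  \partial_r\dot U+\frac12\sum_x\partial_x^2\dot U+a\nabla U\cdot\nabla\dot U+\frac12(\tilde a-a)\|\nabla U\|^2=0\,.
\]
The Feynman--Kac formula gives \ref{i:drho}. Since $\|\nabla U\|^2\le N$, it also shows that $U$ is Lipschitz in $a\in L^1$, uniformly in $(r,h)$.

By the Ruelle cascade representation of the recursion \eqref{e:CH} \cite[Theorem~2.9]{Pan13}, $U(r,h)$ equals a constant plus $\bbE\log\sum_{\gamma,\sigma}p_\gamma e^{h(\sigma)+(\xi_\gamma,\sigma)}$. The random weights $p_\gamma$ and Gaussian vectors $\xi_\gamma$ do not depend on $h$. So the $h$-derivatives of $U$ are expected cumulants of bounded variables. Those of any fixed positive order are therefore bounded uniformly in $(r,h,\rho)$. By \eqref{e:pde}, $U$ is then Lipschitz in $r$. Interpolation between derivatives shows that $U$ and each of its $h$-derivatives are uniformly continuous in $(r,\rho)$, uniformly in $h$. Hence $U$ extends to all $\rho$, and $X$ depends continuously on $(v,\rho)$ by Gr\"onwall's inequality. All the identities above pass to the limit in integrated form.
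\end{proof}

\subsection{The susceptibility at a minimizer}

For $0<s<T$, define
\[
  V(v,s)=\min_\rho\Big\{\varphi(v,\rho)+\frac1{4s}\int r^2\,\rho(\de r)\Big\}\,.
\]
The minimum is attained, by compactness.

\begin{lem}\label{l:contact}
If $\rho$ is a minimizer, then $S(r)=r/s$ and $S'(r)\le1/s$ for all $r\in\supp\rho$. Moreover,
\[
  \varphi(v)-\frac s2\le V(v,s)\le\varphi(v)\,.
\]
\end{lem}

\begin{proof}
Let $\Gamma(r)=\int_r^T(S(r')-r'/s)\,\de r'$, a $C^2$ function. By Lemma~\ref{l:standard}\ref{i:drho}, the derivative of the functional from $\rho$ toward $\tilde\rho$ is $\frac12\int\Gamma\,\de(\tilde\rho-\rho)$. So $\Gamma$ attains its minimum over $[0,T]$ at every point of $\supp\rho$.

Since $\Gamma'(T)=T/s-S(T)>0$, the point $T$ is not a minimum. Since $\Gamma'(0)=-S(0)\le0$, the point $0$ can be a minimum only if $\Gamma'(0)=0$. Hence $\Gamma'=0$ and $\Gamma''\ge0$ on $\supp\rho$, which is the first claim.

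In particular $\supp\rho\subset[0,s]$, so $\varphi(v,\rho)\ge\varphi(v)-s/2$ by Lemma~\ref{l:standard}\ref{i:drho}. The upper bound on $V$ follows by testing $\delta_0$.
\end{proof}

\subsection{Concentration with a relative error}

Fix a probability vector $f$ and let $\bF=\diag(f)$. Writing $m_{r,x}$ for the coordinates of $\bmm_r$, define
\[
  Y_r=\sum_xf(x)m_{r,x}^2\,,\qquad
  Z_r=\sum_xf(x)m_{r,x}(\sigma_x-m_{r,x})\,,\qquad
  L_r=\frac12Y_r+Z_r\,.
\]
Then $\bbE Y_r=S(r)$ and $\bbE Z_r=0$.

\begin{lem}\label{l:BL}
If $\rho$ has finite support and $I\subset\supp\rho$, then
\[
  \Var\Big(\int_IL_r\,\rho(\de r)\Big)\le\int_I\bbE\Tr(\bF\bA_r\bF\bC_r)\,\rho(\de r)\,.
\]
\end{lem}

\begin{proof}
Let $\rho$ have atoms $r_1<\dots<r_k$ with masses $p_1,\dots,p_k$. Put $r_0=0$ and $r_{k+1}=T$. Let $\omega$ consist of $g$ and the increments $(X_{r_{i+1}}-X_{r_i})/\sqrt{r_{i+1}-r_i}$ over the nondegenerate intervals. Then $h_{r_i}=\Pi_i\omega$ for linear maps $\Pi_i$.

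For $1\le i\le k$, on $[r_i,r_{i+1}]$ the process $X$ is the Doob transform of Brownian motion by $e^{a(r_i)U}$. Before $r_1$ it is a Brownian motion. Summation by parts gives
\[
  \sum_{i=1}^ka(r_i)\big(U(r_{i+1},h_{r_{i+1}})-U(r_i,h_{r_i})\big)=U(T,h_T)-\sum_{i=1}^kp_iU(r_i,h_{r_i})\,.
\]
The factor $e^{U(T,h_T)}$ cancels the normalization of the law of $\sigma$. So, given $\sigma$, the vector $\omega$ has density proportional to $e^{-\mathcal V}$ with
\[
  \mathcal V(\omega)=\frac12\|\omega\|^2-(\Pi_{k+1}\omega)(\sigma)+\sum_{i=1}^kp_iU(r_i,\Pi_i\omega)\,.
\]
If $\cH_i\succeq0$ is the Hessian of $U(r_i,\cdot)$ on $\bbR^\Sigma$ at $h_{r_i}$, then $\nabla^2\mathcal V=\bI+\sum_ip_i\Pi_i^\top\cH_i\Pi_i$.

Let $\Phi=\int_IL_r\,\rho(\de r)$, and note that $L_r=\sum_xf(x)(\sigma_xm_{r,x}-\frac12m_{r,x}^2)$. At fixed $\sigma$, the gradient of $\Phi$ in $\omega$ is
\[
  \nabla_\omega\Phi=\sum_{r_i\in I}p_i\Pi_i^\top\cH_iO_i\,,\qquad O_i=\big(\bF(\sigma-\bmm_{r_i}),\cdot\big)\in\bbR^\Sigma\,.
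\]
For any vector $\zeta$, the Cauchy--Schwarz inequality gives
\[
  (\zeta^\top\nabla_\omega\Phi)^2\le\big(\zeta^\top\nabla^2\mathcal V\,\zeta\big)\sum_{r_i\in I}p_i\,O_i^\top\cH_iO_i\,.
\]
Take $\zeta=(\nabla^2\mathcal V)^{-1}\nabla_\omega\Phi$. By Fact~\ref{f:BL},
\[
  \bbE\Var(\Phi\,|\,\sigma)\le\sum_{r_i\in I}p_i\,\bbE\big[(\sigma-\bmm_{r_i})^\top\bF\bA_{r_i}\bF(\sigma-\bmm_{r_i})\big]
  =\int_I\bbE\Tr(\bF\bA_r\bF\bC_r)\,\rho(\de r)\,.
\]
Finally, extend \eqref{e:gauge} by $X_{r,x}\mapsto\chi_xX_{r,x}$. This preserves the joint law and sends $m_{r,x}$ to $\chi_xm_{r,x}$, so it preserves $\Phi$. Hence $\bbE[\Phi\,|\,\sigma]$ is constant and $\Var(\Phi)=\bbE\Var(\Phi\,|\,\sigma)$.
\end{proof}

\begin{lem}\label{l:relative}
Let $v$ and $\rho$ be arbitrary, and let $\theta>0$ satisfy $\|f\|^2S'(r)\le\theta$ on $\supp\rho$. For all $\delta\in(0,1)$,
\[
  \int(Q_f-S^2)\,\de\rho\le\delta\int Q_f\,\de\rho+C\delta^{-3}\theta\log(e+1/\theta)\,.
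\]
\end{lem}

\begin{proof}
We may approximate $\rho$ by finitely supported measures carried by $\supp\rho$. By the continuity in Lemma~\ref{l:standard}, it is enough to treat $\rho$ with finite support. It is also enough to prove the bound with $C\delta$ in place of $\delta$ in the first term.

Write $Q=Q_f$ and $\bar Q=\int Q\,\de\rho$, and set
\[
  y(r)=\bbE Y_r^2\,,\qquad z(r)=\bbE Z_r^2\,,\qquad e(r)=\bbE\Tr(\bF\bC_r\bF\bC_r)\,.
\]
Expanding $\bbE[\sigma_x\sigma_{x'}\,|\,\cF_r]=m_{r,x}m_{r,x'}+(\bC_r)_{xx'}$ gives
\begin{equation}\label{e:split}
  Q=y+2z+e\,,\qquad Q(r)-S(r)^2=\Var(Y_r)+2z(r)+e(r)\,.
\end{equation}

\emph{Step 1: the lowest quantile.} The set $\{r:a(r)\le\delta\}$ is an initial segment of $\rho$-mass at most $\delta$. Since $Q$ is nondecreasing, this set contributes at most $\delta\bar Q$. From now on consider only the set $I_*$ of atoms with $a(r)>\delta$.

\emph{Step 2: the terms $z$ and $e$.} Let $r\in I_*$. Using $f(x)f(x')\le\frac12(f(x)^2+f(x')^2)$, translation invariance and Lemma~\ref{l:standard}\ref{i:AC},
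\[
  \bbE\Tr(\bF\bA_r\bF\bA_r)=\sum_{x,x'}f(x)f(x')\,\bbE(\bA_r)_{xx'}^2\le\|f\|^2S'(r)\le\theta\,.
\]
We have $0\preceq\bC_r\preceq\bA_r/\delta$. Also $\Tr(\bF\bP\bF\bP')$ is monotone in each of $\bP,\bP'\succeq0$. Hence
\begin{equation}\label{e:traces}
  \bbE\Tr(\bF\bA_r\bF\bC_r)\le\theta/\delta\,,\qquad e(r)\le\theta/\delta^2\,.
\end{equation}
By Cauchy--Schwarz,
\begin{equation}\label{e:z}
  z(r)=\bbE\sum_{x,x'}f(x)f(x')m_{r,x}m_{r,x'}(\bC_r)_{xx'}\le\sqrt{y(r)e(r)}\le\delta Q(r)+\theta/\delta^3\,.
\end{equation}

\emph{Step 3: the variance of $Y_r$.} The process $Y_r$ is a nonnegative submartingale. So for $r<r'$,
\begin{equation}\label{e:submart}
  \bbE(Y_{r'}-Y_r)^2=y(r')-y(r)-2\,\bbE[Y_r(Y_{r'}-Y_r)]\le y(r')-y(r)\,.
\end{equation}
The atoms with $y(r)\le\theta$ contribute at most $\theta$ to $\int\Var(Y_r)\,\rho(\de r)$. Split the remaining atoms of $I_*$ into the sets
\[
  I_j=\{r\in I_*:\theta(1+\delta)^{j-1}<y(r)\le\theta(1+\delta)^j\}\,,\qquad j\ge1\,.
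\]
Since $y\le1$, at most $C\delta^{-1}\log(e+1/\theta)$ of these sets are nonempty.

Fix a nonempty $I_j$, and let $\bar Y,\bar Z,\bar L$ be the $\rho$-averages of $Y_r,Z_r,L_r$ over it. For $r\in I_j$, \eqref{e:submart} and Jensen's inequality give $\bbE(Y_r-\bar Y)^2\le\delta y(r)$. Since $\bar Y=2\bar L-2\bar Z$,
\[
  \Var(Y_r)\le2\delta y(r)+2\Var(\bar Y)\le2\delta y(r)+16\Var(\bar L)+16\,\bbE\bar Z^2\,.
\]
Lemma~\ref{l:BL} and \eqref{e:traces} give $\rho(I_j)\Var(\bar L)\le\theta/\delta$. Jensen's inequality gives $\rho(I_j)\bbE\bar Z^2\le\int_{I_j}z\,\de\rho$. Therefore
\[
  \int_{I_j}\Var(Y_r)\,\rho(\de r)\le2\delta\int_{I_j}Q\,\de\rho+16\,\frac\theta\delta+16\int_{I_j}z\,\de\rho\,.
\]
Sum over $j$, and combine with Step 1, \eqref{e:split}, \eqref{e:traces} and \eqref{e:z}. This gives
\[
  \int(Q-S^2)\,\de\rho\le C\delta\bar Q+C\delta^{-3}\theta\log(e+1/\theta)\,.\qedhere
\]
\end{proof}

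\subsection{Interpolating at unequal speeds}

\begin{proof}[Proof of Proposition~\ref{p:range}]
Take $T=2t$. For $\lambda\in(0,1]$ and a probability vector $f$, consider
\[
  \mathcal W_{\lambda,f}(\tau)=V(v+\lambda\tau w_f,\,t-\tau)\,,\qquad0\le\tau<t\,.
\]
By Lemma~\ref{l:standard}\ref{i:dv}, this is a minimum of $C^1$ functions of $\tau$ whose derivatives are locally bounded, uniformly in $\rho$. So it is locally Lipschitz. Wherever it is differentiable, its derivative is the partial derivative of the functional at any minimizer $\rho_\tau$. By Lemma~\ref{l:contact}, $r/(t-\tau)=S(r)$ on $\supp\rho_\tau$. Thus for almost every $\tau$,
\begin{equation}\label{e:flow}
  \mathcal W_{\lambda,f}'(\tau)=\frac14\int\big(S^2-\lambda Q_f\big)\,\de\rho_\tau\,.
\end{equation}

First use \eqref{e:flow} with $\lambda=1$ and the vector $f'$. The derivative is nonpositive because $Q_{f'}\ge S^2$. Letting $\tau\uparrow t$ and using Lemma~\ref{l:contact}, we get the Guerra-type bound
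\begin{equation}\label{e:guerra}
  \varphi(v+tw_{f'})\le V(v,t)\,.
\end{equation}

Next choose $\gamma\in[\delta/2,\delta]$ with $(1-\gamma)^2=1-\delta$, and use \eqref{e:flow} with $\lambda=1-\gamma$ and the vector $f$. The integrand is $\gamma Q_f-(Q_f-S^2)$. By Lemma~\ref{l:contact}, we may apply Lemma~\ref{l:relative} with $\gamma$ in place of $\delta$ and $\theta=\|f\|^2/(t-\tau)$. The relative error there is cancelled exactly by the term $\gamma Q_f$, and
\[
  \mathcal W_{1-\gamma,f}'(\tau)\ge-C\gamma^{-3}\,\frac{\|f\|^2}{t-\tau}\,\log\big(e+t\|f\|^{-2}\big)\,.
\]
Integrate over $0\le\tau\le(1-\gamma)t$, and use $\log(1/\gamma)\le1/\gamma$. Together with the upper bound on $V$ in Lemma~\ref{l:contact}, this yields
\[
  \varphi\big(v+(1-\delta)tw_f\big)\ge V\big(v+(1-\gamma)^2tw_f,\,\gamma t\big)\ge V(v,t)-C\gamma^{-4}\|f\|^2\log\big(e+t\|f\|^{-2}\big)\,.
\]
Combining this with \eqref{e:guerra} proves the proposition.
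\end{proof}

\section{Proof of the infrared bound}
\label{s:ir}

\begin{proof}[Proof of Theorem~\ref{t:ir}]
By translation invariance $\bbE\la R_BR\ra=\bbE\la R^2\ra$, so
\begin{equation}\label{e:pyth}
  \bbE\la(R_B-R)^2\ra=\bbE\la R_B^2\ra-\bbE\la R^2\ra\,.
\end{equation}
This gives the first inequality.

Let $v=\beta^2D_n$ away from $0$, and set $v(0)=\beta^2$. Put $\ell_j=2^j\ell$ and $b_j=\beta^2\ell_j^{d-\alpha}$, and let $k$ be the least integer $j\ge1$ with $\ell_j\ge n$. Let $f_0$ be uniform on $B$. For $1\le j\le k$, let $f_j$ be uniform on a cube of side $\min(\ell_j,n)$. Write $w_j=w_{f_j}$ and $K_j=\bbE\la R_{f_j}^2\ra$. Then $K_0=\bbE\la R_B^2\ra$ and $K_k=\bbE\la R^2\ra$.

\emph{Step 1: one scale.} Fix $j<k$ and $\delta_j\in(0,\frac14]$. Both $w_j$ and $w_{j+1}$ are at most $2\ell_j^{-d}$, and both are supported within distance $2\ell_j$ of the origin. By \eqref{e:D}, there is $c\in(0,1)$ such that
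\[
  v\ge s(w_j+w_{j+1})\,,\qquad s=c\beta^2\ell_j^{-\alpha}\,.
\]
Set $t=\delta_js$ and $v'=v+\Delta$, where $\Delta=t\big((1-\delta_j)w_j-w_{j+1}\big)$. Note that
\begin{equation}\label{e:Delta}
  |\Delta|\le t(w_j+w_{j+1})\le\delta_jv\,.
\end{equation}
Apply Proposition~\ref{p:range} to the profile $v-tw_{j+1}$, with $f=f_j$ and $f'=f_{j+1}$. Since $\ell_j^{-d}\le\|f_j\|^2\le2\ell_j^{-d}$ and $t\ell_j^d\le b_j$,
\begin{equation}\label{e:upper}
  \varphi(v)-\varphi(v')\le C\delta_j^{-4}\ell_j^{-d}\log(e+b_j)\,.
\end{equation}

For the opposite bound, use $\sqrt{1+x}\ge1+\frac x2-\frac{x^2}2$ for $x\ge-1$. With \eqref{e:Delta}, this gives
\[
  \sqrt v\,(\sqrt{v'}-\sqrt v)\ge\frac\Delta2-\frac{\Delta^2}{2v}\ge\frac t2\Big((1-2\delta_j)w_j-(1+\delta_j)w_{j+1}\Big)\,.
\]
Since $G_v\ge0$, Proposition~\ref{p:concave} and \eqref{e:wG} imply
\begin{equation}\label{e:lower}
  \varphi(v)-\varphi(v')\ge\frac t4\Big((1-2\delta_j)K_j-(1+\delta_j)K_{j+1}\Big)\,.
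\end{equation}
Comparing \eqref{e:upper} and \eqref{e:lower}, and using $t\ell_j^d=c\delta_jb_j$, we conclude that
\begin{equation}\label{e:step}
  K_j\le(1+6\delta_j)K_{j+1}+C\delta_j^{-5}\,\frac{\log(e+b_j)}{b_j}\,.
\end{equation}

\emph{Step 2: all scales.} Take $\delta_j=c'\delta\,2^{-j(d-\alpha)/10}$. Choose $c'=c'(d,\alpha)\le\frac14$ so small that $\prod_{j\ge0}(1+6\delta_j)\le1+\delta$ for all $\delta\in(0,1)$. Since $b_j=2^{j(d-\alpha)}b$, iterating \eqref{e:step} gives
\[
  K_0\le(1+\delta)K_k+\frac{C\delta^{-5}}b\sum_{j\ge0}2^{-j(d-\alpha)/2}\big(\log(e+b)+jd\big)
  \le(1+\delta)K_k+C\delta^{-5}\,\frac{\log(e+b)}b\,.\qedhere
\]
\end{proof}

\section{The infinite-volume limit and the critical point}
\label{s:critical}

\subsection{Regularity in the volume and the temperature}

We regard $G_{n,\beta}$ as a periodic function on $\bbZ^d$.

\begin{lem}\label{l:limit}
For all $\beta>0$ and $z\in\bbZ^d$, the limit $G_\beta(z)=\lim_nG_{n,\beta}(z)$ exists. Moreover, for all $n$ and $\beta,\beta'>0$,
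\begin{align}
  \label{e:volume}\sum_{0<|z|<n/(2d)}D(z)\big(G_{n,\beta}(z)-G_\beta(z)\big)^2&\le16d\,\eps_n\,,\\
  \label{e:temp}\sum_{z\ne0}D(z)\big(G_\beta(z)-G_{\beta'}(z)\big)^2&\le4(\beta-\beta')^2/\beta^2\,.
\end{align}
\end{lem}

\begin{proof}
Partition $\Lambda_{kn}$ into $k^d$ cubes of side $n$. Let $u_{xy}=\beta\sqrt{D_{kn}(x-y)/2}$. Let $u'_{xy}=\beta\sqrt{D_n(x-y)/2}$ if $x,y$ lie in the same cube, and $u'_{xy}=0$ otherwise. Then $u$ describes the model on $\Lambda_{kn}$, while $u'$ describes $k^d$ independent copies of the model on $\Lambda_n$.

Inside each cube $u'\ge u$, and the arrays $u_{xy}^2$ and $(u'_{xy})^2$ have the same row sums. For a given $z$, the fraction of sites $x$ such that $x$ and $x+z$ lie in different cubes is at most $\min(1,d|z|/n)$. Hence
\[
  \|u-u'\|^2\le\sum_{x,y}\big|u_{xy}^2-(u'_{xy})^2\big|=2\sum_{x,y\text{ in different cubes}}u_{xy}^2\le d\beta^2(kn)^d\eps_n\,.
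\]
If $|z|<n/(2d)$, then for at least half of the sites $x$ the segment from $x$ to $x+z$ stays in one cube, and then $G^{u'}_{x,x+z}=G_{n,\beta}(z)$. So Corollary~\ref{c:lip} gives
\[
  \sum_{0<|z|<n/(2d)}D(z)\big(G_{n,\beta}(z)-G_{kn,\beta}(z)\big)^2\le16d\,\eps_n\,.
\]
Comparing each of $n$ and $n'$ with $nn'$ shows that $G_{n,\beta}(z)$ is a Cauchy sequence. Letting $k\to\infty$ gives \eqref{e:volume}.

For \eqref{e:temp}, apply Corollary~\ref{c:lip} on $\Lambda_n$ to the arrays for $\beta$ and $\beta'$. Then let $n\to\infty$ and use Fatou's lemma.
\end{proof}

For $\ell\le n$, let $K_{n,\ell}(\beta)=\bbE\la R_B^2\ra$, where $B$ is a cube of side $\ell$. Then
\[
  K_{n,\ell}(\beta)=\sum_{z\in\bbZ^d}\pi_\ell(z)G_{n,\beta}(z)\,,\qquad
  \pi_\ell(z)=\ell^{-d}\prod_{i=1}^d\Big(1-\frac{|z_i|}\ell\Big)_+\,.
\]
Let $K_\ell(\beta)$ be the limit as $n\to\infty$. By \eqref{e:D}, $\sum_{z\ne0}\pi_\ell(z)^2/D(z)\le C\ell^\alpha$. So Lemma~\ref{l:limit} and Cauchy--Schwarz give
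\begin{align}
  \label{e:Kvolume}|K_{n,\ell}(\beta)-K_\ell(\beta)|&\le C\ell^{\alpha/2}\eps_n^{1/2}&&\text{if }\ell\le n/(2d)\,,\\
  \label{e:Ktemp}|K_\ell(\beta)-K_\ell(\beta')|&\le C\ell^{\alpha/2}|\beta-\beta'|&&\text{if }\beta,\beta'\ge\tfrac14\,.
\end{align}

\subsection{High temperature}

The absence of order at high temperature is classical \cite{FZ87}. Here is a short proof of the form we need.

\begin{lem}\label{l:high}
If $\beta\le\frac14$, then $\sum_{x\in\Lambda_n}G_{n,\beta}(x)\le2$ for all $n$.
\end{lem}

\begin{proof}
Consider all models on $\Lambda_n$ with independent centered Gaussian couplings $\beta J_{xy}$ of variances $v_{xy}\le\beta^2D_n(x-y)$. Let $G^*(x,y)$ be the supremum of $\bbE\la\sigma_x\sigma_y\ra^2$ over these models. It is symmetric and translation invariant. Put $\chi=\sum_xG^*(0,x)$.

Fix one such model and $x\ne0$, and multiply the variances $v_{0y}$ by $t\in[0,1]$. Write
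\[
  p=\la\sigma_0\sigma_x\ra\,,\qquad q_y=\la\sigma_y\sigma_x\ra\,,\qquad r_y=\la\sigma_0\sigma_y\ra\,.
\]
At $t=0$ we have $p=0$. The first two derivatives of $p$ in the coupling between $0$ and $y$ are $q_y-pr_y$ and $-2r_y(q_y-pr_y)$. Gaussian integration by parts gives
\[
  \frac{\de}{\de t}\bbE p^2=\sum_{y\ne0}v_{0y}\,\bbE\big[q_y^2-4pq_yr_y+3p^2r_y^2\big]\le\sum_{y\ne0}v_{0y}\,\bbE\big[3q_y^2+5p^2\big]\,.
\]
Hence
\[
  G^*(0,x)\le3\beta^2\sum_yD_n(y)G^*(y,x)+5\beta^2G^*(0,x)\,.
\]
Summing over $x\ne0$ gives $\chi-1\le8\beta^2\chi\le\chi/2$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
\emph{Part \ref{i:limit}.} Let $n\to\infty$ in Theorem~\ref{t:ir}, with $B$ a cube of side $\ell$. This gives
\[
  \limsup_nM_n(\beta)\le K_\ell(\beta)\le(1+\delta)\liminf_nM_n(\beta)+C\delta^{-5}\,\frac{\log(e+b)}b\,.
\]
Letting $\ell\to\infty$ and then $\delta\to0$ shows that $M(\beta)$ exists. For $\beta\ge\frac14$, $\ell\ge2$ and $\delta\in(0,1)$, the same display reads
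\begin{equation}\label{e:ir-infinite}
  M(\beta)\le K_\ell(\beta)\le(1+\delta)M(\beta)+C\delta^{-5}\ell^{\alpha-d}\log\ell\,.
\end{equation}

Now let $B$ contain at least half of the cube $\{|x|\le\ell\}$, and let $n\ge2\ell+1$. By translation invariance and \eqref{e:pyth},
\[
  \Big|\frac1{|B|}\sum_{x\in B}G_{n,\beta}(x)-M_n(\beta)\Big|=\big|\bbE\la\sigma^1_0\sigma^2_0(R_B-R)\ra\big|\le\big(\bbE\la R_B^2\ra-\bbE\la R^2\ra\big)^{1/2}\,.
\]
By Theorem~\ref{t:ir}, the right side tends to $0$ as $\ell\to\infty$, uniformly in $n$ and $B$. Let $n\to\infty$, and take for $B$ in turn the halves of the cube on which $G_\beta$ is largest and smallest, rounding their sizes up. Both averages tend to $M(\beta)$. The median of $G_\beta$ on the cube lies between them, and the mean absolute deviation from the median is at most their difference. This proves part~\ref{i:limit}.

\emph{Part \ref{i:cont}.} Lemma~\ref{l:high} gives $M=0$ on $(0,\frac14]$, so $\beta_c\ge\frac14$. Theorem~\ref{t:ir} with $\ell=1$, $B=\{0\}$ and $\delta=\frac12$ gives
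\[
  1\le\tfrac32M(\beta)+C\beta^{-2}\log(e+\beta^2)\,,
\]
so $\beta_c\le C$.

For $\beta,\beta'\ge\frac14$, \eqref{e:ir-infinite} and \eqref{e:Ktemp} give
\begin{equation}\label{e:holder}
  M(\beta')\le K_\ell(\beta')\le(1+\delta)M(\beta)+C\delta^{-5}\ell^{\alpha-d}\log\ell+C\ell^{\alpha/2}|\beta-\beta'|\,.
\end{equation}
When $0<|\beta-\beta'|\le1$, take $\ell=\lceil2|\beta-\beta'|^{-1/\alpha}\rceil$ and $\delta=\ell^{-(d-\alpha)/10}$. Since $M\le1$, this bounds $M(\beta')-M(\beta)$ by a constant times a positive power of $|\beta-\beta'|$. Exchanging $\beta$ and $\beta'$ shows that $M$ is H\"older continuous. As $M$ vanishes below $\beta_c$, it vanishes at $\beta_c$.

\emph{Part \ref{i:eta}.} For $\beta\le\frac14$, the sum is at most $2$ by Lemma~\ref{l:high}. Let $\beta>\frac14$ and $M(\beta)=0$. We have $G_\beta\ge0$, and $\pi_{2\ell}(z)\ge(4\ell)^{-d}$ for $|z|\le\ell$. So \eqref{e:ir-infinite} with $\delta=\frac12$ gives
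\[
  \sum_{|x|\le\ell}G_\beta(x)\le(4\ell)^dK_{2\ell}(\beta)\le C\ell^\alpha\log\ell\,.
\]

\emph{Part \ref{i:near}.} Apply \eqref{e:holder} with $\beta=\beta_c$, $\beta'=\beta_c+\tau$, $\delta=\frac12$ and $\ell=\lceil2\tau^{-2/(2d-\alpha)}\rceil$. Both $\ell^{\alpha-d}$ and $\tau\ell^{\alpha/2}$ are of order $\tau^{2\kappa}$, which gives the first bound.

For the second, take $\ell=\lceil2\eps_n^{-1/(2d-\alpha)}\rceil$. Since $\eps_n\ge1/n$ and $2d-\alpha>1$, we have $\ell\le n/(2d)$ once $n\ge C$. For smaller $n$ the claim is trivial. By Theorem~\ref{t:ir}, \eqref{e:Kvolume} and \eqref{e:ir-infinite},
\[
  M_n(\beta_c)\le K_{n,\ell}(\beta_c)\le C\ell^{\alpha-d}\log\ell+C\ell^{\alpha/2}\eps_n^{1/2}\le C\eps_n^\kappa\log(e/\eps_n)\,.\qedhere
\]
\end{proof}

\end{document}
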